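\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Free cumulants for every Dyson index]{Higher order free cumulants for every Dyson index:\\ R-transform formulas in all orders and genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the functional relations between correlation functions and higher order free cumulants for real, complex and quaternionic random matrices, and in fact for every Dyson index $\beta>0$. They hold for any number of traces and to all orders in $1/N$. One finite residue formula gives the correlation functions in terms of the cumulants, and the same formula with one sign reversed gives the inverse relation. This is a $\beta$-deformation of the $x$--$y$ duality known for $\beta=2$. As consequences we compute all $1/N$ corrections for sums of independent matrices, prove that the $b$-Hurwitz numbers of every rational weight have rational generating functions, and obtain R-transform formulas for Jack-deformed random Young diagrams.
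\end{abstract}

\maketitle

\section{Introduction}

Voiculescu's $R$-transform computes the limiting spectrum of a sum of independent matrices in general position. Collins, Mingo, \'Sniady and Speicher \cite{CMSS} set out to do the same for all correlation functions, that is, for the joint cumulants of traces. They introduced free cumulants of every order, showed that these add under such sums, and found the functional relation between correlation functions and cumulants in second order. They left two problems open. The relations of order three and higher seemed out of reach, and the case of real matrices was postponed.

The first problem was solved by Borot, Charbonnier, Garcia-Failde, Leid and Shadrin \cite{BCGLS}, to all orders in $1/N$. Their relations turned out to be the $x$--$y$ duality of topological recursion \cite{ABDKS}. A combinatorial approach is given in \cite{Li}, and a recent second order formula for products in \cite{ALS}. All of this concerns unitary invariance. The proof in \cite{BCGLS} rests on Schur functions and free fermions. For real or quaternionic matrices the Schur functions become zonal polynomials, and that method no longer applies.

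Much less is known for $\beta\neq2$. For real matrices there are theories of the leading covariance \cite{Re} and of the first correction to the mean \cite{CM}. For general $\beta$ there are limit theorems proved through Bessel and Jack generating functions \cite{BCG,Hu,CDM}, and recursions for particular models \cite{CE,BEMP,CDO}. To our knowledge, general functional relations have not been obtained.

We obtain them here for every $\beta>0$, in every order and every genus, and in both directions (Theorem \ref{main}). The dependence on $\beta$ is very simple. Each term belongs to a diagram, and it carries a factor $2/\beta$ for each loop and a factor $2/\beta-1$ for each marked vertex.

The proof builds on three known ideas. Moments are extracted from Bessel generating functions by Dunkl operators, as in \cite{BCG}. On symmetric functions these operators are expressed through the Lax operator of Nazarov and Sklyanin \cite{NS}, which is also the main tool of Chapuy and Do\l\k{e}ga \cite{CD}. Finally, the Lax operator is to leading order a Toeplitz operator, a point of view developed for Jack measures by Moll \cite{Mo}. In our situation the Toeplitz operator has an elementary inverse. Its Wiener--Hopf factors cancel along the perturbation series, except for a logarithmic derivative. What remains is a local formula, and it is the same formula in both directions.

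Our results concern the $1/N$ expansion of polynomial statistics of one matrix, which may be a sum of independent ones. We do not treat general non-commutative polynomials. For $\beta\notin\{1,2,4\}$ the sum of two ensembles is a linear functional whose positivity is conjectured \cite{GM}. We neither prove nor use this conjecture.

\subsection*{Overview of the article}
In Section \ref{s:results} we state the main results and work out the first cases. Section \ref{s:prel} collects what we need about Dunkl operators and symmetric functions. In Section \ref{s:forward} we prove the R-transform formula, and in Section \ref{s:inverse} its inverse. In Section \ref{s:matrices} we return to matrices of finite size and their sums. Sections \ref{s:hurwitz} and \ref{s:young} contain the applications to Hurwitz numbers and to Young diagrams.

\section{Motivation and Statement of the Main Results}\label{s:results}

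\subsection{Moments and cumulants for general $\beta$}

Throughout we put
$$\alpha=2/\beta,\qquad b=\alpha-1,\qquad \hbar=1/N .$$
Thus $b=1,0,-\frac12$ for real, complex and quaternionic matrices. We write $c_n$ for classical cumulants and $p_k$ for power sums. For a tuple $\mathbf k=(k_1,\dots,k_n)$ of positive integers we put $|\mathbf k|=\sum k_i$.

Let $\beta\in\{1,2,4\}$, and let $A$ be a self-adjoint $N\times N$ random matrix with moments of all orders. Assume that $A$ is invariant under the orthogonal, unitary or symplectic group, and let $a=(a_1,\dots,a_N)$ be its eigenvalues. Consider the formal series
\begin{equation}\label{e:IZ}
Z(x)=\EE\exp\Bigl(\alpha^{-1}N\sum_i x_iA_{ii}\Bigr).
\end{equation}
It is an averaged Itzykson--Zuber integral, and it is multiplicative for sums of independent invariant matrices. It is characterized (see for instance \cite{BCG}) by
\begin{equation}\label{e:bessel}
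f(D_1,\dots,D_N)Z\big|_{x=0}=\EE f(a)\qquad\text{for all symmetric polynomials } f .
\end{equation}
Here
$$D_i=\hbar\alpha\frac{\partial}{\partial x_i}+\hbar\sum_{j\ne i}\frac{1-s_{ij}}{x_i-x_j}$$
are the rescaled Dunkl operators, and $s_{ij}$ exchanges $x_i$ and $x_j$. Condition \eqref{e:bessel} makes sense for every $\beta$.

\begin{definition}
Let $\beta>0$. An \emph{ensemble} of size $N$ is a linear functional $\EE$ on the symmetric polynomials in $a_1,\dots,a_N$ with $\EE1=1$. Let $Z$ be the unique symmetric power series satisfying \eqref{e:bessel}. The \emph{correlation moments} of the ensemble are
$$m^{(N)}_{\mathbf k}=\alpha^{1-n}N^{n-2}\,c_n\bigl(p_{k_1}(a),\dots,p_{k_n}(a)\bigr).$$
Its \emph{free cumulants} $\kappa^{(N)}_{\mathbf k}$, for $|\mathbf k|\le N$, are symmetric in the $k_i$ and are defined by
$$\alpha\log Z=\sum_{n\ge1}\frac{\hbar^{n-2}}{n!}\sum_{k_1,\dots,k_n}\kappa^{(N)}_{\mathbf k}\prod_{i=1}^n\frac{p_{k_i}(x)}{k_i}$$
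up to terms of degree greater than $N$.
\end{definition}

\begin{remark}
Let $\beta=1$ or $2$. By invariance, \eqref{e:IZ} extends from diagonal matrices $x$ to all self-adjoint ones. Differentiating shows that $\alpha^{n-1}N^{2-n-|\mathbf k|}\kappa^{(N)}_{\mathbf k}$ is the classical cumulant of the entries of $A$ along $n$ disjoint cycles of lengths $k_1,\dots,k_n$. So for $\beta=2$ the limits of the $\kappa^{(N)}_{\mathbf k}$ are the higher order free cumulants of \cite{CMSS}.
\end{remark}

\begin{definition}
The moments of a sequence of ensembles have a \emph{topological expansion} if for every $\mathbf k$ there is an asymptotic expansion
$$m^{(N)}_{\mathbf k}\sim\sum_{g\in\{0,\frac12,1,\frac32,\dots\}}m_{g;\mathbf k}\,N^{-2g}.$$
We use the same terminology for the cumulants, with coefficients $\kappa_{g;\mathbf k}$.
\end{definition}

\begin{notation}
We form the generating series
$$W_{g,n}(z_1,\dots,z_n)=\sum_{\mathbf k}m_{g;\mathbf k}\prod_i z_i^{-k_i-1},$$
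$$R_{g,n}(w_1,\dots,w_n)=\sum_{\mathbf k}\kappa_{g;\mathbf k}\prod_i w_i^{k_i-1},$$
and put $G(z)=1/z+W_{0,1}(z)$ and $K(w)=1/w+R_{0,1}(w)$. The families $\tilde W$ and $\tilde R$ agree with $W$ and $R$, except that
$$\tilde W_{0,2}=W_{0,2}+\frac1{(z_1-z_2)^2},\qquad \tilde R_{0,2}=R_{0,2}+\frac1{(w_1-w_2)^2},$$
$$\tilde R_{\frac12,1}=R_{\frac12,1}-\frac bw .$$
\end{notation}

\subsection{Diagrams and the R-transform formulas}

\begin{definition}
A \emph{diagram} of order $n$ consists of the following data:
\begin{itemize}
\item[$\diamond$] a set of vertices $\{1,\dots,r\}$, cut into $n$ non-empty consecutive intervals called \emph{chains};
\item[$\diamond$] a subset $S$ of the vertices, called \emph{crosscaps};
\item[$\diamond$] a partition $\pi$ of the remaining vertices;
\item[$\diamond$] for each block $B\in\pi$ a number $h_B\in\{0,\frac12,1,\dots\}$, with $h_B>0$ if $|B|=1$.
\end{itemize}
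We write $i(j)$ for the number of the chain that contains the vertex $j$. The diagram is \emph{connected} if the blocks of $\pi$ link all chains together. In that case its number of \emph{loops} and its \emph{genus} are
$$\ell=\sum_{B}(|B|-1)-(n-1)\ \ge0,\qquad g=\sum_Bh_B+\ell+\frac{|S|}2 .$$
\end{definition}

Note that
\begin{equation}\label{e:euler}
2g+2n-2=|S|+\sum_B\bigl(2h_B-2+2|B|\bigr)\ge r .
\end{equation}
Hence there are only finitely many connected diagrams of a given order and genus.

\begin{definition}
For a function $\xi$ and a family $F=(F_{h,s})$ of symmetric functions of $s$ variables, we put
\begin{multline}\label{e:T}
\cT^\pm_{g,n}[\xi,F](u_1,\dots,u_n)=\sum\alpha^{\ell}(\pm b)^{|S|}\ \Res_{v_r}\cdots\Res_{v_1}\ \prod_{j=1}^r\frac1{\xi(u_{i(j)})-\xi(v_j)}\\
\cdot\prod_{j\text{ not last}}\frac1{v_{j+1}-v_j}\ \prod_{j\in S}E_j\ \prod_{B\in\pi}F_{h_B,|B|}(v_B).
\end{multline}
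The sum runs over the connected diagrams of order $n$ and genus $g$, and ``last'' means last in its chain. The symbol $\Res_{v_j}$ denotes the sum of the residues at $v_j=u_1,\dots,u_n$. Finally,
\begin{equation}\label{e:E}
E_j=\frac1{v_j-u_{i(j)}}+\frac{\xi'(v_j)}{\xi(u_{i(j)})-\xi(v_j)}+\frac1{v_{j+1}-v_j},
\end{equation}
where the third term is omitted if $j$ is last.
\end{definition}

The residues require only Taylor expansions at the points $u_i$. So \eqref{e:T} is a finite rational expression in the $u_i$ and in derivatives of the data at these points. In particular it makes sense for our formal series.

\begin{theorem}\label{main}
Let $\beta>0$. The moments of a sequence of ensembles have a topological expansion if and only if the cumulants do. In that case $K(G(z))=z$, and for all $(g,n)\ne(0,1)$ we have
\begin{align}
W_{g,n}\bigl(K(u_1),\dots,K(u_n)\bigr)&=\cT^+_{g,n}[K,\tilde R](u_1,\dots,u_n),\label{e:forward}\\
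R_{g,n}\bigl(G(u_1),\dots,G(u_n)\bigr)&=\cT^-_{g,n}[G,\tilde W](u_1,\dots,u_n)+\delta_{g,\frac12}\delta_{n,1}\frac b{G(u_1)} .\label{e:inverse}
\end{align}
If one of the two expansions exists only up to some genus, then so does the other, and the formulas hold up to that genus.
\end{theorem}

For $\beta=2$ the crosscaps disappear, and we obtain another form of the relations of \cite{BCGLS}. In genus zero there are neither loops nor crosscaps. Hence the leading correlation moments of every order satisfy the same relations for all $\beta$, once the factor $\alpha^{n-1}$ has been removed.

\begin{example}\label{ex}
1) For $(g,n)=(0,2)$ there is a single diagram. The residue in $v_1$ is taken at $u_1$, and those in $v_2$ at $u_2$ and $u_1$. The result is the second order formula of \cite{CMSS},
$$W_{0,2}(z_1,z_2)=G'(z_1)G'(z_2)\,\tilde R_{0,2}\bigl(G(z_1),G(z_2)\bigr)-\frac1{(z_1-z_2)^2}.$$

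2) For $(g,n)=(\frac12,1)$ there are two diagrams, each with one vertex. They give
\begin{equation}\label{e:half}
W_{\frac12,1}(z)=-G'(z)\,R_{\frac12,1}(G(z))-\frac b2\,\frac{d}{dz}\log\bigl((1/G)'(z)\bigr).
\end{equation}

3) Suppose that $R_{0,1}$ is the only non-zero cumulant series. Put
$$U(s)=\frac s{K(u+s)-K(u)},\qquad e(s)=\frac{U'(s)}{U(s)}-\frac1{u+s}.$$
Then
$$K'(u)\,W_{1,1}(K(u))=\alpha\,[s^3]U+b^2\Bigl(e(0)\,[s^1](eU)+[s^2](eU)\Bigr).$$
For the Gaussian $\beta$-ensemble we have $K(w)=1/w+w$, and this becomes
\begin{align*}
W_{1,1}(z)&=\frac{\alpha+5b^2G(z)^2}{(z^2-4)^{5/2}}+\frac{3b^2G(z)}{(z^2-4)^2}\\
&=\frac{\alpha+3b^2}{z^5}+\frac{10\alpha+32b^2}{z^7}+\cdots
\end{align*}
At $\beta=1$ we recover the known coefficients $5$ and $52$ of $N^{-2}$ in the fourth and sixth moments of the GOE.
\end{example}

\subsection{Sums of random matrices}

The two directions of Theorem \ref{main} together solve the addition problem.

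\begin{theorem}\label{sums}
Let $\beta\in\{1,2,4\}$. Let $A_N$ and $B_N$ be independent self-adjoint random matrices, one of which is invariant, and assume that the moments of both have topological expansions. Then so do the moments of $A_N+B_N$, and for all $g$ and $n$
$$R^{A+B}_{g,n}=R^A_{g,n}+R^B_{g,n}.$$
Hence every $W^{A+B}_{g,n}$ is obtained in finitely many explicit steps, by applying \eqref{e:inverse} to $A$ and to $B$, adding, and applying \eqref{e:forward}.

For arbitrary $\beta>0$ the same holds for the ensemble defined by $Z=Z_AZ_B$.
\end{theorem}

For instance, let $G$ be the limiting Cauchy transform of the sum, and let $\omega_A=K_A\circ G$ and $\omega_B=K_B\circ G$ be the subordination functions. Then \eqref{e:half} gives
$$W^{A+B}_{\frac12,1}=\omega_A'\,W^A_{\frac12,1}(\omega_A)+\omega_B'\,W^B_{\frac12,1}(\omega_B)+\frac b2\,\frac d{dz}\log\frac{(1/G)'}{\omega_A'\,\omega_B'} .$$

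\section{Preliminaries}\label{s:prel}

\subsection{The Dunkl pairing}
For polynomials $f,g$ in $x_1,\dots,x_N$ put $[f,g]=f(D)g|_{x=0}$. We use the following facts, due to Dunkl \cite{Du89,Du91}. The operators $D_i$ commute. The bilinear form $[\cdot,\cdot]$ is symmetric, $S_N$-invariant and positive definite on real polynomials, and different degrees are orthogonal. By its definition, multiplication by $x_i$ is adjoint to $D_i$.

\subsection{Symmetric functions and the Lax operator}
Let $\cS=\CC[p_1,p_2,\dots]$, graded by $\deg p_k=k$. We equip it with the symmetric bilinear form for which $\la1,1\ra=1$ and the adjoint of $p_k$ is
$$p_k^\perp=\alpha k\,\partial/\partial p_k .$$
Let $\cH=\cS[w]$, with $\deg w=1$ and $\la fw^i,gw^j\ra=\delta_{ij}\la f,g\ra$. We denote by $\iota:\cS\to\cH$ the inclusion and by $\varepsilon:\cH\to\cS$ the evaluation at $w=0$, and we put $df=(f-\varepsilon f)/w$. Then $\varepsilon$ is adjoint to $\iota$, and $d$ is adjoint to multiplication by $w$. The operators
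$$L=\sum_{k\ge1}\bigl(p_kd^k+w^kp_k^\perp\bigr)+b\,w\partial_w,\qquad\Gamma=1+\hbar L$$
are self-adjoint and preserve the degree.

The substitution $w=x_1$, $p_k=p_k(x)$ identifies the elements of $\cH$ of degree less than $N$ with the polynomials of that degree which are symmetric in $x_2,\dots,x_N$.

\begin{lemma}\label{l:dunkl}
Under this substitution we have
$$D_1=d\,\Gamma,\qquad D_1x_1=\Gamma+\hbar b,\qquad \frac1N\sum_{i=1}^Nf(x_i)=\varepsilon\Gamma f .$$
\end{lemma}

\begin{proof}
The chain rule gives $\alpha\,\partial/\partial x_1=\alpha\partial_w+\sum_kw^{k-1}p_k^\perp$. Moreover,
$$\sum_{j=1}^N\frac{f(w)-f(x_j)}{w-x_j}=N\,df+\sum_{k\ge1}p_kd^{k+1}f,$$
where the term $j=1$ is $\partial_wf$. Removing that term and adding the two contributions yields $D_1=d\Gamma$. The second formula follows from $dLw=L+b$. For the third, write $f=\sum f_kw^k$. Then both sides are equal to $f_0+\hbar\sum_{k\ge1}p_kf_k$.
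\end{proof}

It follows that, on symmetric polynomials,
\begin{equation}\label{e:P}
P_k:=\sum_iD_i^k=\hbar^{-1}\varepsilon\Gamma(d\Gamma)^k\iota .
\end{equation}
For $k\ge1$ this is a polynomial in $\hbar$. Since $d\iota=0$, its value at $\hbar=0$ is $\varepsilon d^kL\iota=p_k^\perp$.

\subsection{The moment--cumulant relation}
In degrees at most $N$ we define an operator $O$ on $\cS$ by $\la f,Og\ra=[f,g]$. It is self-adjoint and preserves the degree, and we have
\begin{equation}\label{e:OP}
O1=1,\qquad p_k^\perp O=OP_k .
\end{equation}
By \eqref{e:P}, the matrix of $O$ in each degree is a polynomial in $\hbar$ which does not otherwise depend on $N$. It is the identity at $\hbar=0$. We may therefore treat $\hbar$ as an indeterminate, and $O$ is then invertible.

For a symmetric family $\gamma=(\gamma_{\mathbf k})$ we put
$$Z[\gamma]=\exp\Bigl(\alpha^{-1}\sum_{n\ge1}\frac{\hbar^{n-2}}{n!}\sum_{k_1,\dots,k_n}\gamma_{\mathbf k}\prod_i\frac{p_{k_i}}{k_i}\Bigr).$$
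The numbers $p_{k_1}^\perp\cdots p_{k_n}^\perp Z[\gamma]|_{p=0}$ are the moments which belong to the classical cumulants $\alpha^{n-1}\hbar^{n-2}\gamma_{\mathbf k}$. For an ensemble this says that $\la f,Z[m^{(N)}]\ra=\EE f(a)$. Thus \eqref{e:bessel} takes the form
\begin{equation}\label{e:mc}
Z[m]=O\,Z[\kappa]
\end{equation}
in degrees at most $N$. Most of our work goes into the following formal statement.

\begin{theorem}\label{formal}
Let $m$ and $\kappa$ be families with values in $\CC((\hbar))$ which satisfy \eqref{e:mc}.

1) If $\kappa_{\mathbf k}=\sum_{g\ge0}\kappa_{g;\mathbf k}\hbar^{2g}$ for all $\mathbf k$, then the $m_{\mathbf k}$ are also power series in $\hbar$, we have $K(G(z))=z$, and \eqref{e:forward} holds.

2) If $m_{\mathbf k}=\sum_{g\ge0}m_{g;\mathbf k}\hbar^{2g}$ for all $\mathbf k$, then the $\kappa_{\mathbf k}$ are also power series in $\hbar$, and \eqref{e:inverse} holds.
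\end{theorem}

\subsection{A Wick formula}
From now on our operators act on formal series in $w$ and the $p_k$. We also allow Laurent series in $w$ with finitely many negative powers for each monomial in the $p_k$. We denote by $\Pi$ the projection onto the non-negative powers of $w$, and by $\oint dw$ the coefficient of $w^{-1}$.

Fix a family $\gamma_{\mathbf k}=\sum_{h\ge0}\gamma_{h;\mathbf k}\hbar^{2h}$, and put
$$y(w)=\sum_{k\ge1}\gamma_{0;k}w^k,\qquad J(w)=\hbar\sum_{k\ge1}\bigl(p_kw^{-k-1}+w^{k-1}p_k^\perp\bigr)-\frac{y(w)}w .$$
With $V=J(w)+\hbar b\,\partial_w$ we then have
\begin{equation}\label{e:split}
\hbar L=y+\Pi\,wV .
\end{equation}

\begin{lemma}\label{l:wick}
Put
$$F_{h,s}(v_1,\dots,v_s)=\sum_{\mathbf k}\gamma_{h;\mathbf k}\prod_iv_i^{k_i-1}+\frac{\delta_{h,0}\delta_{s,2}}{(v_1-v_2)^2}.$$
Then, as expansions in the region $|v_1|<\dots<|v_r|$,
$$J(v_1)\cdots J(v_r)Z[\gamma]\Big|_{p=0}=\sum_{\pi,(h_B)}\ \prod_{B\in\pi}\alpha^{|B|-1}\hbar^{2h_B-2+2|B|}F_{h_B,|B|}(v_B).$$
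The sum runs over the partitions $\pi$ of $\{1,\dots,r\}$, with $h_B>0$ whenever $|B|=1$.
\end{lemma}

\begin{proof}
Move all multiplication operators $p_k$ to the left, where they vanish at $p=0$. Passing the multiplication part of $J(v_j)$ through $J(v_i)$, for $i<j$, produces the scalar
$$\hbar^2\alpha\sum_kk\,v_i^{k-1}v_j^{-k-1}=\frac{\hbar^2\alpha}{(v_i-v_j)^2}.$$
The remaining derivatives act on an exponential. They give a sum over partitions, in which a block of size $s$ contributes $\alpha^{s-1}\hbar^{2s-2}\sum_{\mathbf k}\gamma_{\mathbf k}\prod v_i^{k_i-1}$. The term $-y/w$ in $J$ cancels the singletons with $h_B=0$.
\end{proof}

\subsection{Toeplitz operators with one root}
In the next lemma all coefficients are series in a small parameter, which will be $1/z$ or the argument of $R_{g,n}$.

\begin{lemma}\label{l:toeplitz}
Let $\psi(w)=(w-\tau)/\chi(w)$, where $\tau$ is small and $\chi$ is a non-zero scalar times an invertible power series. Then the operator $M\varphi=\Pi(\psi\varphi/w)$ is invertible, and
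$$(M^{-1}\Pi f)(w)=\chi(w)\oint\frac{v\,f(v)}{(v-w)(v-\tau)}\,dv,$$
where the kernel is expanded in powers of $w/v$ and $\tau/v$.
\end{lemma}

\begin{proof}
Put $f_+=\Pi f$. The equation $M\varphi=f_+$ says that $\psi\varphi-wf_+$ is constant. Setting $w=\tau$ determines the constant, and we get
$$\varphi(w)=\chi(w)\,\frac{wf_+(w)-\tau f_+(\tau)}{w-\tau}.$$
The stated formula is then checked on monomials $f=v^k$.
\end{proof}

\section{R-transform formulas}\label{s:forward}

In this section we prove the first part of Theorem \ref{formal}. We take $\gamma=\kappa$, so that $K=(1+y)/w$. Let $u=1/z+\cdots$ be the series determined by $K(u)=z$.

\subsection{The resolvent as a sum over chains}

\begin{proposition}\label{p:chain}
With $P_0=\hbar^{-1}$ we have
\begin{equation}\label{e:chain}
\hbar\sum_{k\ge0}\frac{P_k}{z^{k+1}}=u+\sum_{r\ge1}\oint\prod_{j=1}^r\frac{J(v_j)+\hbar b\,(E_j-1/v_j)}{z-K(v_j)}\,dv_j\ \prod_{j<r}\frac1{v_{j+1}-v_j}.
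\end{equation}
Here $E_j$ is given by \eqref{e:E}, for a single chain and $\xi=K$. The operators are ordered from left to right, and all kernels are expanded in the region $|u|<|v_1|<\dots<|v_r|$.
\end{proposition}

\begin{proof}
By \eqref{e:P}, the left hand side is $\varepsilon\Gamma(z-d\Gamma)^{-1}\iota$. By \eqref{e:split},
$$z-d\Gamma=M-\Pi V,\qquad M\varphi=\Pi\bigl((z-K)\varphi\bigr),$$
and
$$\varepsilon\Gamma\varphi=\varphi(0)+\oint V\varphi\,dw .$$
Lemma \ref{l:toeplitz} applies to $M$ with $\tau=u$ and
$$\chi(w)=\frac{w-u}{w\,(z-K(w))},\qquad\chi(0)=u .$$
It gives $M^{-1}1=\chi$. Therefore
$$(z-d\Gamma)^{-1}\iota=\sum_{r\ge0}\varphi_r,\qquad\varphi_r=(M^{-1}\Pi V)^r\chi,$$
and this sum is finite for each power of $1/z$.

For $r\ge1$ the lemma gives $\varphi_r(0)=\oint\frac u{v-u}V\varphi_{r-1}\,dv$. We add to this the term $\oint V\varphi_{r-1}\,dv$ and obtain
$$\varepsilon\Gamma(z-d\Gamma)^{-1}\iota=u+\sum_{r\ge1}\oint\frac v{v-u}\,V\varphi_{r-1}\,dv .$$
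Now apply the lemma $r-1$ more times. The variable $v_j$ then contributes the factor
$$\frac{v_j}{v_j-u}\bigl(J(v_j)+\hbar b\,\partial_{v_j}\bigr)\frac{\chi(v_j)}{v_{j+1}-v_j},$$
where the denominator $v_{j+1}-v_j$ is absent for $j=r$. The assertion follows from the two identities
$$\frac{v\,\chi(v)}{v-u}=\frac1{z-K(v)},\qquad\frac{\chi'(v)}{\chi(v)}=\frac1{v-u}+\frac{K'(v)}{z-K(v)}-\frac1v .$$
\end{proof}

\subsection{Summation over diagrams}

\begin{proof}[Proof of Theorem \ref{formal}, part 1]
We multiply $n$ copies of \eqref{e:chain}, at points $z_i=K(u_i)$, and number all integration variables from left to right. We apply the product to $Z[\kappa]$ and put $p=0$. By \eqref{e:OP} and \eqref{e:mc},
$$P_{k_1}\cdots P_{k_n}Z[\kappa]\big|_{p=0}=p^\perp_{k_1}\cdots p^\perp_{k_n}Z[m]\big|_{p=0}.$$
So the left hand side is a generating series of joint moments.

On the right hand side we choose one of the three terms $J(v_j)$, $\hbar bE_j$ and $-\hbar b/v_j$ at each vertex, and we apply Lemma \ref{l:wick}. The second choice is a crosscap. The third is absorbed in the singleton blocks with $h_B=\frac12$, and it turns $R_{\frac12,1}$ into $\tilde R_{\frac12,1}$. We obtain a sum over diagrams, in which empty chains of weight $u_i$ are also allowed.

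The weight of a diagram is the product of the weights of its connected components, because no factor involves variables from two components. Passing from moments to classical cumulants therefore selects the connected diagrams. The empty chain survives only for $n=1$.

The cumulant on the left hand side is
$$\delta_{n,1}\,z_1^{-1}+\alpha^{n-1}\hbar^{2n-2}\sum_{\mathbf k}m_{\mathbf k}\prod_iz_i^{-k_i-1}.$$
By \eqref{e:euler}, a connected diagram of genus $g$ carries the factor
$$\alpha^{n-1+\ell}\,b^{|S|}\,\hbar^{2n-2+2g}.$$
Hence the $m_{\mathbf k}$ are power series in $\hbar$, and $G(z)=u$. We also get \eqref{e:forward}, but with the formal integrals $\oint$ in place of the residues.

It remains to evaluate these integrals. After clearing denominators, each coefficient of the claimed identity involves only finitely many cumulants. So we may assume that the $R_{h,s}$ are polynomials. Then the $\oint$ are contour integrals over small circles $|v_1|<\dots<|v_r|$ which enclose all the $u_i$.

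We integrate $v_1$ first, then $v_2$, and so on. When we reach $v_j$, each earlier variable has been set equal to one of the $u_i$, possibly after differentiation. The function $1/K$ is injective near the origin, so the only possible poles inside the circle are $u_1,\dots,u_n$ and $0$. At $v_j=0$ the factor $1/(K(u_{i(j)})-K(v_j))$ vanishes, while the weight of the vertex has at most a simple pole. So there is no residue at $0$, and $\oint dv_j=\Res_{v_j}$.
\end{proof}

\section{Inversion}\label{s:inverse}

The identity \eqref{e:forward} determines the cumulants recursively. To obtain them in closed form we need the inverse of $O$.

\subsection{An intertwining relation}
The next identity is, in adjoint form, a case of the decomposition equation of \cite{CD}. We give a short proof from the Dunkl pairing.

\begin{proposition}\label{p:inter}
For $k\ge1$ we have
$$\hbar\,O\,p_k^\perp\,O^{-1}=\varepsilon\,(\Gamma^{-1}d)^k\,\Gamma\iota .$$
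\end{proposition}

\begin{proof}
In each degree both sides are rational in $\hbar$. It is thus enough to take $\hbar=1/N$ with $N$ large. Define $\Omega$ on $\cH$, in degrees less than $N$, by $\la f,\Omega g\ra=[f,g]$. It is self-adjoint. Lemma \ref{l:dunkl} gives three relations.

First, $D_1x_1=\Gamma+\hbar b$ is self-adjoint for both forms. Hence $\Omega\Gamma=\Gamma\Omega$.

Secondly, $[wf,g]=[f,d\Gamma g]$. Hence $d\Omega=\Omega d\Gamma$.

Thirdly, for symmetric $g$ the $S_N$-invariance gives
$$[f,g]=\Bigl[\frac1N\sum_if(x_i),g\Bigr]=\la\varepsilon\Gamma f,Og\ra=\la f,\Gamma\iota Og\ra .$$
Hence $\Omega\iota=\Gamma\iota O$.

Put $\tilde\Omega=\Omega\Gamma^{-1}$. These relations and the adjoint of the third one become
$$\tilde\Omega\Gamma=\Gamma\tilde\Omega,\qquad\tilde\Omega d=\Gamma^{-1}d\,\tilde\Omega,\qquad\tilde\Omega\iota=\iota O,\qquad\varepsilon\tilde\Omega=O\varepsilon .$$
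Since $\hbar p_k^\perp=\varepsilon d^k\Gamma\iota$, we conclude that
$$\hbar\,Op_k^\perp=\varepsilon\tilde\Omega d^k\Gamma\iota=\varepsilon(\Gamma^{-1}d)^k\Gamma\iota\,O .$$
\end{proof}

\subsection{The dual sum over chains}
We now take $\gamma=m$. We write $t$ for the variable of $\cH$ and keep $w$ as a generating variable. Put
$$\hat G(t)=t\,(1+y(t))=G(1/t).$$
Let $\tau=w+\cdots$ be the solution of $\hat G(\tau)=w$, and put $u=1/\tau$. Thus $G(u)=w$.

\begin{proposition}\label{p:dualchain}
We have
\begin{multline}\label{e:dualchain}
\hbar\sum_{k\ge1}w^{k-1}Op_k^\perp O^{-1}=u-\frac1w\\
+\sum_{r\ge1}\oint\prod_{j=1}^r\frac{v_j^{-2}J(1/v_j)-\hbar b\,E_j}{w-G(v_j)}\,dv_j\ \prod_{j<r}\frac1{v_{j+1}-v_j}.
\end{multline}
Here $E_j$ is given by \eqref{e:E} with $\xi=G$. The integrals are formal residues in the local coordinates $t_j=1/v_j$, taken in the region $|\tau|<|t_1|<\dots<|t_r|$.
\end{proposition}

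\begin{proof}
By Proposition \ref{p:inter}, the left hand side is $\varepsilon Q^{-1}d\Gamma\iota$, where $Q=\Gamma-wd$. By \eqref{e:split},
$$Q=M+\Pi\,tV,\qquad M\varphi=\Pi\bigl((\hat G-w)\varphi/t\bigr),\qquad d\Gamma\iota=y/t+\Pi J .$$
Lemma \ref{l:toeplitz} applies to $M$ with
$$\chi(t)=\frac{t-\tau}{\hat G(t)-w},\qquad\chi(0)=\frac\tau w .$$
We may expand $Q^{-1}$ in powers of $\Pi tV=\hbar L-y$. Indeed, $\hbar L$ preserves the degree and is divisible by $\hbar$, while $y$ raises the degree. So the expansion converges $\hbar$-adically in each degree and for each power of $w$.

Using $y=\hat G/t-1$, we find
$$\varphi_0:=M^{-1}(y/t)=\frac{y(t)-y(\tau)}{\hat G(t)-w}=\frac1t-\eta(t),\qquad\eta(t)=\frac{w\,\chi(t)}{\tau\,t}.$$
Also $\varphi_0(0)=y(\tau)/w=u-1/w$. Since $\Pi tV(1/t)=\Pi J$, we obtain
$$Q^{-1}d\Gamma\iota=\varphi_0+Q^{-1}\Pi\,tV\eta=\varphi_0+\sum_{r\ge1}(-1)^{r-1}(M^{-1}\Pi\,tV)^r\eta .$$

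We evaluate at $t=0$ and use Lemma \ref{l:toeplitz}. The factor $\chi(0)$ cancels the factor $w/\tau$ in $\eta$, and the $r$-th term becomes
$$(-1)^{r-1}\oint\prod_{j=1}^r\frac{t_j\bigl(J(t_j)+\hbar b\,e_j\bigr)}{\hat G(t_j)-w}\,dt_j\ \cdot\frac1{t_r}\prod_{j<r}\frac{t_{j+1}}{t_{j+1}-t_j}.$$
Here
$$e_j=\frac{\chi'(t_j)}{\chi(t_j)}+\frac1{t_{j+1}-t_j}\quad(j<r),\qquad e_r=\frac{\chi'(t_r)}{\chi(t_r)}-\frac1{t_r}.$$

Now substitute $t_j=1/v_j$. We have $dt_j=-t_j^2\,dv_j$ and
$$\frac{(-1)^{r-1}}{t_r}\prod_{j<r}\frac{t_{j+1}}{t_{j+1}-t_j}=\prod_{j=1}^rv_j\ \prod_{j<r}\frac1{v_{j+1}-v_j}.$$
Moreover,
$$t_j^2\,\frac{\chi'(t_j)}{\chi(t_j)}=\frac1{v_j}-\frac1{v_j-u}-\frac{G'(v_j)}{w-G(v_j)},$$
$$\frac{t_j^2}{t_{j+1}-t_j}=-\frac1{v_j}-\frac1{v_{j+1}-v_j}.$$
Hence $t_j^2e_j=-E_j$ for every $j$, and \eqref{e:dualchain} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formal}, part 2]
We multiply $n$ copies of \eqref{e:dualchain}, at points $w_i=G(u_i)$, apply the product to $Z[m]$ and put $p=0$. Since $O^{-1}Z[m]=Z[\kappa]$ and $O$ preserves constant terms, the left hand side is a generating series of moments. Its classical cumulant is
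$$\alpha^{n-1}\hbar^{2n-2}\sum_{\mathbf k}\kappa_{\mathbf k}\prod_iw_i^{k_i-1}.$$

On the right hand side we use Lemma \ref{l:wick} and the identity
$$\prod_{i=1}^sv_i^{-2}\cdot F_{h,s}(1/v_1,\dots,1/v_s)=\tilde W_{h,s}(v_1,\dots,v_s).$$
As in Section \ref{s:forward}, the cumulant is the sum over connected diagrams, now with weight $-b$ for each crosscap. In particular the $\kappa_{\mathbf k}$ are power series in $\hbar$.

To evaluate the integrals we may assume that the $W_{h,s}$ are polynomials in the variables $1/z_i$. The integral over $v_j$ is then the sum of the residues at $u_1,\dots,u_n$ and at $v_j=\infty$. Near infinity the factor $1/(w_{i(j)}-G(v_j))$ is bounded, and the integrand is $O(v_j^{-2})$ in each of the following cases.
\begin{itemize}
\item[$\diamond$] The vertex $j$ lies in a block. Then the block weight is $O(v_j^{-2})$.
\item[$\diamond$] The vertex $j$ is a crosscap and its chain has another vertex. Then $E_j=O(v_j^{-1})$, and there is a further factor $1/(v_{j+1}-v_j)$ or $1/(v_j-v_{j-1})$. This decay persists when the residues in the earlier variables are taken.
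\end{itemize}
The only remaining case is a chain which consists of one crosscap. By connectedness this chain is the whole diagram, and $(g,n)=(\frac12,1)$. The differential form is then
$$-\frac{b\,E_1\,dv_1}{w_1-G(v_1)}\sim-\frac{b\,dv_1}{w_1v_1},$$
and its residue at infinity is $b/w_1$. This is the last term of \eqref{e:inverse}.
\end{proof}

\section{Random matrices and their sums}\label{s:matrices}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{e:mc}, for large $N$ each $m^{(N)}_{\mathbf k}$ is a polynomial in the $\kappa^{(N)}_{\mathbf l}$ with $|\mathbf l|\le|\mathbf k|$, and conversely. The coefficients of these polynomials are fixed rational functions of $\hbar$. Applying Theorem \ref{formal} to families which do not depend on $\hbar$, we see that the coefficients have no pole at $\hbar=0$.

Hence an asymptotic expansion on one side, to any given order, implies an expansion to the same order on the other side. The two formal expansions satisfy \eqref{e:mc}, so Theorem \ref{formal} gives \eqref{e:forward} and \eqref{e:inverse}.
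\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
Conjugate both matrices by the same independent Haar distributed element of the group. This does not change the spectra. Since one matrix was invariant, the two new matrices are independent and both are invariant. Then \eqref{e:IZ} gives $Z_{A+B}=Z_AZ_B$. So the free cumulants add for every $N$, and Theorem \ref{main} applies. For general $\beta$ the product formula is the definition of the sum.
\end{proof}

\begin{remark}
The proof uses only that the coefficients are regular at $\hbar=0$. Suppose that $A_N$ and $B_N$ are deterministic and uniformly bounded, and that one of them is randomly rotated. Then no convergence needs to be assumed. The formulas, applied to the actual Cauchy transforms of $A_N$ and $B_N$, give every correlation moment of the sum up to an error $O(N^{-j})$, for any prescribed $j$.
\end{remark}

\section{Weighted Hurwitz numbers}\label{s:hurwitz}

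Let $\mathsf J_\lambda$ be the Jack polynomials with parameter $\alpha$, normalized so that $p_1^{|\lambda|}$ has coefficient $1$. Put $j_\lambda=\la\mathsf J_\lambda,\mathsf J_\lambda\ra$. The box in row $i$ and column $j$ has content $c=\alpha(j-1)-(i-1)$. We use the Cauchy identity \cite{St},
$$\sum_\lambda\frac{\mathsf J_\lambda(p)\mathsf J_\lambda(q)}{j_\lambda}=\exp\Bigl(\alpha^{-1}\sum_k\frac{p_kq_k}k\Bigr),$$
and the Jack expansion of the Bessel function \cite{BF}. In our normalization the latter says that a deterministic spectrum $a$ has
$$Z=\sum_\lambda\frac{\mathsf J_\lambda(a)\mathsf J_\lambda(x)}{j_\lambda\prod_{\square\in\lambda}(1+\hbar c(\square))}.$$
Comparing these two formulas with \eqref{e:mc}, we get
$$O\,\mathsf J_\lambda=\prod_{\square\in\lambda}\bigl(1+\hbar c(\square)\bigr)\,\mathsf J_\lambda .$$

Let $\Phi$ be a power series with $\Phi(0)=1$, and let $q(t)=\sum_{k\ge1}q_kt^k$. Define a family $H$ by
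$$Z[H]=\sum_\lambda\frac{\mathsf J_\lambda(p)\,\mathsf J_\lambda(q_1/\hbar,q_2/\hbar,\dots)}{j_\lambda}\prod_{\square\in\lambda}\Phi\bigl(\hbar c(\square)\bigr).$$
Its coefficients $H_{g;\mathbf k}$ are the weighted $b$-Hurwitz numbers of \cite{CD}, which count branched coverings of the sphere by orientable and non-orientable surfaces. Put
$$H_{g,n}(X_1,\dots,X_n)=\sum_{\mathbf k}H_{g;\mathbf k}\prod_iX_i^{k_i}.$$
For $b=0$ closed formulas for these series were found in \cite{BDKS}. For general $b$ their continuation to a rational curve was proved in \cite{CDO} for certain weights.

\begin{theorem}
Let $\Phi$ be any rational function with $\Phi(0)=1$, and let $q$ be a polynomial. Put $X(t)=t/\Phi(q(t))$. Then $H_{0,1}(X(t))=q(t)$, and for all $\alpha>0$ and all $g$ and $n$ the series
$$H_{g,n}\bigl(X(t_1),\dots,X(t_n)\bigr)$$
is a rational function of $t_1,\dots,t_n$.
\end{theorem}

\begin{proof}
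For $\Phi=1$ the Cauchy identity gives $H_{0,1}=q$, and all other series vanish. It therefore suffices to show that the assertion is preserved when $\Phi(c)$ is multiplied by $(1+\sigma c)^{\pm1}$, with $\sigma\in\CC\setminus\{0\}$.

This multiplication applies $O^{\pm1}$ to $Z[H]$, with $\hbar$ replaced by $\sigma\hbar$ in the operator. Writing $Z[H]$ in terms of $\sigma\hbar$ multiplies $H_{g;\mathbf k}$ by $\sigma^{2-2g-n}$. So Theorem \ref{formal} applies.

For the exponent $+1$ we use \eqref{e:forward} with $u=X(t)$. Then $K(u)=(1+\sigma q(t))/X(t)$. The new variable is
$$1/z=X(t)/(1+\sigma q(t)),$$
and $zG(z)-1=\sigma q(t)$.

For the exponent $-1$ we use \eqref{e:inverse} with $u=1/X(t)$. The new variable is
$$w=G(u)=X(t)(1+\sigma q(t)),$$
and $wR_{0,1}(w)=\sigma q(t)$.

This proves the claim about $H_{0,1}$. By induction, the old series are rational functions of the $t_i$ which are regular at the origin. The same holds for their derivatives with respect to the $X(t_i)$ and for the restrictions of these to diagonals. Hence the finite sums \eqref{e:T} are rational in the $t_i$.
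\end{proof}

\section{Young diagrams}\label{s:young}

It was anticipated in \cite{CMSS} that higher order cumulants also govern the fluctuations of random Young diagrams. The method of Section \ref{s:forward} gives the corresponding R-transform formulas. Here $\hbar>0$ is a small scaling parameter. We put
$$\mathsf G_\lambda(z)=\frac1z\prod_{\square\in\lambda}\frac{(z-\hbar c(\square))\,(z-\hbar c(\square)-\hbar b)}{(z-\hbar c(\square)-\hbar\alpha)\,(z-\hbar c(\square)+\hbar)} .$$
This is the Cauchy transform of Kerov's transition measure of the rescaled diagram. For $\alpha=1$ that measure is the distribution of a rescaled Jucys--Murphy element. The theorem of Nazarov and Sklyanin \cite{NS} (see also \cite{CDM}) states that
\begin{equation}\label{e:NS}
\varepsilon\,(z-\hbar L)^{-1}\iota\,\mathsf J_\lambda=\mathsf G_\lambda(z)\,\mathsf J_\lambda .
\end{equation}

Let $\lambda$ be a random diagram depending on $\hbar$, whose size has moments of all orders. Define $\kappa$ by
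$$Z[\kappa]=\EE\bigl[\hbar^{|\lambda|}\,\mathsf J_\lambda(p_1+1/\hbar,p_2,p_3,\dots)\bigr].$$
The right hand side is the generating series of the expected Jack characters. Asymptotic conditions on this series are the usual hypotheses in limit theorems for Young diagrams \cite{Sn,CDM}.

\begin{theorem}
Assume that $\kappa$ has a topological expansion as $\hbar\to0$, and put $K(w)=1/w+wR_{0,1}(w)$. Then, coefficient by coefficient in the $1/z_i$,
$$\alpha^{1-n}\hbar^{2-2n}\,c_n\bigl(\mathsf G_\lambda(z_1),\dots,\mathsf G_\lambda(z_n)\bigr)\sim\sum_{g\ge0}\hbar^{2g}\,Y_{g,n}(z_1,\dots,z_n).$$
The series $Y_{0,1}$ is the inverse function of $K$. For $(g,n)\ne(0,1)$, the series $Y_{g,n}(K(u_1),\dots,K(u_n))$ is given by the formula \eqref{e:T} for $\cT^+_{g,n}[K,\tilde R]$, with the integrand multiplied by
$$u_1\cdots u_n\prod_{j\text{ not first in its chain}}v_j .$$
\end{theorem}

\begin{proof}
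The shift of $p_1$ by $1/\hbar$ turns $\hbar L$ into $d+\hbar L$. By \eqref{e:NS}, the joint moments of the $\mathsf G_\lambda(z_i)$ are obtained by applying the operators $\varepsilon(z_i-d-\hbar L)^{-1}\iota$ to $Z[\kappa]$ and putting $p=0$. Their coefficients are polynomials in finitely many $\kappa_{\mathbf k}$ and in $\hbar^{\pm1}$, so we may work with formal expansions.

By \eqref{e:split} we have $z-d-\hbar L=M-\Pi wV$, where $M\varphi=\Pi((z-K)\varphi)$ as before. We repeat the proof of Proposition \ref{p:chain} with $wV$ in place of $V$. This multiplies the weight of the vertex $j$ by $v_j$. In addition, the outer operator is now $\varepsilon$ instead of $\varepsilon\Gamma$. So the first vertex of a chain carries the kernel $u/(v-u)$ instead of $v/(v-u)$, and its total extra factor is $u$.

The extra factors have no poles. The summation over diagrams and the evaluation by residues are therefore the same as in Section \ref{s:forward}.
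\end{proof}

\begin{thebibliography}{BCGLS}

\bibitem[ABDKS]{ABDKS} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, and S.~Shadrin: A universal formula for the $x-y$ swap in topological recursion. arXiv:2212.00320.

\bibitem[ALS]{ALS} O.~Arizmendi, L.~Lionni, and S.~Sigarreta: The second order $R$ transform for products of free operators. arXiv:2611.36275.

\bibitem[BF]{BF} T.~Baker and P.~Forrester: The Calogero--Sutherland model and generalized classical polynomials. {\em Comm. Math. Phys.} 188, 1997.

\bibitem[BCG]{BCG} F.~Benaych-Georges, C.~Cuenca, and V.~Gorin: Matrix addition and the Dunkl transform at high temperature. {\em Comm. Math. Phys.} 394, 2022.

\bibitem[BEMP]{BEMP} M.~Berg\`ere, B.~Eynard, O.~Marchal, and A.~Prats-Ferrer: Loop equations and topological recursion for the arbitrary-$\beta$ two-matrix model. {\em J. High Energy Phys.}, 2012.

\bibitem[BCGLS]{BCGLS} G.~Borot, S.~Charbonnier, E.~Garcia-Failde, F.~Leid, and S.~Shadrin: Functional relations for higher-order free cumulants. arXiv:2112.12184.

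\bibitem[BDKS]{BDKS} B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, and S.~Shadrin: Explicit closed algebraic formulas for Orlov--Scherbin $n$-point functions. {\em J. \'Ec. polytech. Math.} 9, 2022.

\bibitem[CM]{CM} G.~C\'ebron and J.~Mingo: Infinitesimal freeness for orthogonally invariant random matrices. Preprint.

\bibitem[CD]{CD} G.~Chapuy and M.~Do\l\k{e}ga: Non-orientable branched coverings, $b$-Hurwitz numbers, and positivity for multiparametric Jack expansions. {\em Adv. Math.} 409, 2022.

\bibitem[CE]{CE} L.~Chekhov and B.~Eynard: Matrix eigenvalue model: Feynman graph technique for all genera. {\em J. High Energy Phys.}, 2006.

\bibitem[CDO]{CDO} N.~K.~Chidambaram, M.~Do\l\k{e}ga, and K.~Osuga: $b$-Hurwitz numbers from refined topological recursion. Preprint, 2024.

\bibitem[CM\'SS]{CMSS} B.~Collins, J.~Mingo, P.~\'Sniady, and R.~Speicher: Second order freeness and fluctuations of random matrices III. Higher order freeness and free cumulants. {\em Doc. Math.} 12:1--70, 2007.

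\bibitem[CDM]{CDM} C.~Cuenca, M.~Do\l\k{e}ga, and A.~Moll: Universality of global asymptotics of Jack-deformed random Young diagrams at varying temperatures. arXiv:2304.04089.

\bibitem[Du89]{Du89} C.~Dunkl: Differential-difference operators associated to reflection groups. {\em Trans. Amer. Math. Soc.} 311, 1989.

\bibitem[Du91]{Du91} C.~Dunkl: Integral kernels with reflection group invariance. {\em Canad. J. Math.} 43, 1991.

\bibitem[GM]{GM} V.~Gorin and A.~Marcus: Crystallization of random matrix orbits. {\em Int. Math. Res. Not.}, 2020.

\bibitem[Hu]{Hu} J.~Huang: Law of large numbers and central limit theorems through Jack generating functions. {\em Adv. Math.} 380, 2021.

\bibitem[Li]{Li} L.~Lionni: From higher order free cumulants to non-separable hypermaps. arXiv:2212.14885.

\bibitem[Mo]{Mo} A.~Moll: Gaussian asymptotics of Jack measures on partitions from weighted enumeration of ribbon paths. {\em Int. Math. Res. Not.}, 2023.

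\bibitem[NS]{NS} M.~Nazarov and E.~Sklyanin: Integrable hierarchy of the quantum Benjamin--Ono equation. {\em SIGMA} 9, 078, 2013.

\bibitem[Re]{Re} C.~E.~I.~Redelmeier: Real second-order freeness and the asymptotic real second-order freeness of several real matrix models. {\em Int. Math. Res. Not.}, 2014.

\bibitem[\'Sn]{Sn} P.~\'Sniady: Gaussian fluctuations of characters of symmetric groups and of Young diagrams. {\em Probab. Theory Related Fields} 136, 2006.

\bibitem[St]{St} R.~Stanley: Some combinatorial properties of Jack symmetric functions. {\em Adv. Math.} 77, 1989.

\end{thebibliography}

\end{document}
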